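\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rd}{\operatorname{rd}}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf{1}}

\title{How many metric spaces embed in $L_p$?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The set of all metric spaces on $n$ points of bounded diameter is known to be close to a cube of dimension $\binom n2$. For every $2<p<\infty$, we determine the size of the part of this set that embeds in $L_p$, in two senses. First, its volume is $\Theta(n^{-1/p})^{\binom n2}$, and a corresponding upper bound holds for the edge lengths of an arbitrary graph. Second, the distances in an $n$-point subset of $L_p$ of polynomial aspect ratio can be recorded up to a factor $1+\eps$ in $O(n\eps^{-p}\log n)$ bits, which is optimal for $\eps\ge n^{-1/p+\delta}$. From the volume bound we deduce that every weighted graph has a reweighted subgraph with $O(n\eps^{-p})$ edges that preserves the $p$-energy of every function up to a factor $1\pm\eps$. This too is optimal. The last two results extend theorems of Indyk and Wagner and of Batson, Spielman, and Srivastava from $p=2$ to all finite $p>2$.
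\end{abstract}

\maketitle

\section{Introduction}

Write $[n]:=\{1,\dotsc,n\}$ and identify a metric on $[n]$ with its array of distances $d\in\R^{\binom n2}$. The metrics of diameter at most $2$ form the \emph{metric polytope} $\M_n$. Kozma, Meyerovitch, Peled, and Samotij~\cite{KMPS} proved that
\begin{equation}\label{eq:KMPS}
  \log\vol(\M_n)=\Theta(n^{3/2}),
\end{equation}
so that $\M_n$ is hardly larger than the cube $[1,2]^{\binom n2}$, which it contains. The same cube governs the discrete problem~\cite{BW,MT}: at any fixed small precision, there are $\exp(\Theta(n^2))$ distinguishable members of $\M_n$.

Every finite metric space embeds isometrically in $L_\infty$, so these are statements about finite subsets of $L_\infty$. Our aim is to find their counterparts in $L_p=L_p[0,1]$. For $p\le2$, the power $d^{p/2}$ of an $L_p$ metric is Euclidean, and positive semidefinite matrices provide the necessary tools. No such description is available for larger $p$.

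\emph{Throughout the paper we fix $2<p<\infty$, we write $\|\cdot\|$ for the norm of $L_p$, and we let $c$ and $C$ denote positive constants that depend only on $p$.} Define
\[
  \M_n^p:=\{d\in\M_n: d\text{ embeds isometrically in }L_p\}.
\]
More generally, given a graph on $[n]$ with edge set $E$, call a vector $d\in\R^E$ \emph{realisable} if there is an $f\colon[n]\to L_p$ with $d_{xy}=\|f(x)-f(y)\|$ for all $xy\in E$. Our first theorem concerns volume.

\begin{thm}\label{thm:volume}
For every $n\ge2$,
\begin{equation}\label{eq:volume}
  c\,n^{-1/p}\le \vol(\M_n^p)^{1/\binom n2}\le C\,n^{-1/p}.
\end{equation}
Moreover, for every graph with $n$ vertices and $m\ge1$ edges and all positive numbers $(\ell_e)_{e\in E}$, the realisable vectors occupy at most a $(Cn/m)^{m/p}$ fraction of the box $\prod_e[0,\ell_e]$.
\end{thm}

Together with~\eqref{eq:KMPS}, this shows that a uniformly chosen member of $\M_n$ embeds in $L_p$ with probability $\exp\big(-\frac1p\binom n2\log n+O(n^2)\big)$.

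Our second theorem treats the discrete problem. Consider the metrics on $[n]$ that embed in $L_p$ and have all distances in $[1,\Phi]$. Let $\NN_p(n,\eps,\Phi)$ be the least size of a family of arrays such that each of these metrics agrees with some member of the family, in every coordinate, up to a factor $1+\eps$. Thus $\log_2\NN_p$ is the number of bits needed to record such a metric approximately.

\begin{thm}\label{thm:count}
If $n^{-1/p}\le\eps\le1/2$ and $\Phi\ge4$, then
\begin{align*}
  \log\NN_p(n,\eps,\Phi)&\le Cn\big(\eps^{-p}\log n+\log\log\Phi\big),\\
  \log\NN_p(n,\eps,\Phi)&\ge cn\big(\eps^{-p}\log(2n\eps^p)+\log\log\Phi\big).
\end{align*}
\end{thm}

The two bounds have the same order when $\eps\ge n^{-1/p+\delta}$ for a fixed $\delta>0$. In particular, for fixed $\eps$ and polynomial $\Phi$, there are only $n^{\Theta(n)}$ distinguishable $n$-point subsets of $L_p$, just as in Hilbert space.

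The fact that Theorem~\ref{thm:volume} holds on every graph has a consequence that does not mention metrics. The \emph{$p$-energy} associated with nonnegative edge weights $w$ is
\[
  \En_w(f):=\sum_{xy\in E}w_{xy}\,|f(x)-f(y)|^p,\qquad f\colon[n]\to\R.
\]

\begin{thm}\label{thm:sparse}
For every weighted graph $(E,w)$ on $[n]$ and every $\eps\in(0,1/2]$, there are nonnegative weights $w'$, supported on at most $Cn\eps^{-p}$ edges of $E$, such that
\begin{equation}\label{eq:sparse}
  (1-\eps)\,\En_w(f)\le\En_{w'}(f)\le(1+\eps)\,\En_w(f)\qquad\text{for all }f\colon[n]\to\R.
\end{equation}
For the complete graph with unit weights and $n\ge2$, at least $c\min\{n\eps^{-p},n^2\}$ edges are necessary.
\end{thm}

\subsection*{Reader's guide}
All three upper bounds come from one encoding result, Theorem~\ref{thm:encoding}. Its analytic half is proved in Section~\ref{sec:chains} and its combinatorial half in Section~\ref{sec:skeleton}. Theorems~\ref{thm:volume}, \ref{thm:count}, and~\ref{thm:sparse} are deduced in Sections~\ref{sec:volume}, \ref{sec:count}, and~\ref{sec:sparse}, respectively. Apart from basic properties of Poisson processes, the only substantial results that we quote are two theorems of convex geometry, both stated in Section~\ref{sec:sparse}. Section~\ref{sec:discussion} collects some open questions.

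\subsection*{Related work}
For $p=2$, Theorem~\ref{thm:sparse} is due to Batson, Spielman, and Srivastava~\cite{BSS}, following work of Bencz\'ur and Karger~\cite{BK} and of Spielman and Teng~\cite{ST}. That case implies the bound $O(n\eps^{-2})$ for all $1\le p\le2$. For $p>2$, the theory of general subspaces of $L_p$~\cite{BLM} gives about $n^{p/2}$ edges, which says nothing once $p\ge4$. Spanners give a nearly linear number of edges, but with a loss that grows with $n$ in place of $1\pm\eps$, see~\cite{ABKS}.

The Euclidean case of Theorem~\ref{thm:count} is due to Indyk and Wagner~\cite{IW}; Alon and Klartag~\cite{AK} solved the corresponding problem with additive error. The bound for general $p$ in~\cite{IW} grows linearly with the ambient dimension. We know of no earlier proof, for any $p>2$ and even for fixed $\eps$, of the bound $O(n\log n)$ in Theorem~\ref{thm:count} or of the bound $O(n)$ in Theorem~\ref{thm:sparse}. As for volumes, the cut polytope and the elliptope, which correspond to $p=1$ and $p=2$, both have volume $\Theta(n^{-1/2})^{\binom n2}$, see~\cite{ADD}.

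Several of our tools are borrowed. The random rescaling of coordinates in Section~\ref{sec:chains} is a form of the precision sampling of Andoni, Krauthgamer, and Onak~\cite{AKO}. It was applied to vectors of bounded norm in~\cite{Bao}, and the exponent in $\eps^{-p}$ appears in the communication problem studied in~\cite{ABF}. The use of nets across scales follows~\cite{IW}, and the distinction between crowded and uncrowded points in Section~\ref{sec:skeleton} comes from the spanners of Elkin and Peleg~\cite{EP}. Sparsification by repeated partial colouring is due to Reis and Rothvoss~\cite{RR1}.

\subsection{Proof outline}
When $p>2$, one cannot attach a short summary to each vector of $L_p$ so that distances can be estimated from the summaries~\cite{BJKS}. One can, however, summarise a vector of \emph{bounded} norm, at a cost polynomial in the bound. We therefore summarise a small number of differences $f(x)-f(y)$, rather than the points $f(x)$ themselves.

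\subsubsection*{Step I (a skeleton)}
In any metric space we find a family of \emph{links}, divided into levels. Two points at distance about one are joined by a path that uses at most two links of each level. A link of level $l$ has length $O(5^l)$, and for $l\ge0$ there are $O(n\Gamma^{1-l})$ such links, where $\Gamma$ is as large a constant as we wish. Long links are thus rare enough to be described very accurately.

\subsubsection*{Step II (estimating a sum)}
We must recover the norm of the sum of the vectors along such a path from separate summaries of its terms. A summary retains only the large coordinates of a randomly rescaled vector. An exact identity, Lemma~\ref{lem:identity}, removes the bias caused by discarding the other coordinates, and this yields the sharp exponent. Coordinates are identified by short random names, which keeps the cost independent of $n$.

\subsubsection*{Step III (duality)}
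The first two steps describe the edge lengths of any graph, up to an average relative error $\eps$, in $O(n\eps^{-p})$ bits. The realisable vectors therefore have small volume. By duality, the changes of edge weights that barely affect the energy have large volume, and one of them deletes a quarter of the edges.

\section{Encoding a sum of vectors}\label{sec:chains}

We treat the elements of $L_p$ as measurable functions. A \emph{word} is a finite binary string $\sigma$, and $|\sigma|$ is its length. All our words are self-delimiting, so that they may be concatenated. An integer $a$ is written in $O(\log(2+|a|))$ bits.

Fix an integer $k\ge1$. A \emph{chain} is a sequence $(a_l,b_l)_{l\ge-k}$ of pairs of vectors in $L_p$, all but finitely many of them zero, such that the sums $g_l:=\sum_{i\ge l}(a_i+b_i)$ and $g:=g_{-k}$ satisfy
\begin{equation}\label{eq:chain}
  \|a_l\|,\|b_l\|\le2\cdot5^l\ \ (l\ge-k),\qquad \|g_l\|\le5^l\ \ (l\ge0),\qquad \|g\|\le1.
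\end{equation}
We call $a_l$ and $b_l$ the \emph{terms of level $l$}. A level is \emph{low} if $l<k$ and \emph{high} otherwise.

\begin{prop}\label{prop:chain}
There is a constant $C_1=C_1(p)\ge1$ with the following property. One can assign, on a common probability space, a random word $\sigma_l(v)$ to each $l\ge-k$ and each $v\in L_p$ with $\|v\|\le2\cdot5^l$, so that $\sigma_l(0)$ is deterministic and:
\begin{enumerate}
\item[(i)] $\E|\sigma_l(v)|$ is at most $C_12^l\,2^{pk}$ if $l<0$ and at most $C_1^{l+1}2^{pk}$ if $l\ge0$;
\item[(ii)] there is a deterministic function $\mathrm{Dec}$ such that, for every chain,
\[
  \E\Big|\mathrm{Dec}\big((\sigma_l(a_l),\sigma_l(b_l))_{l\ge-k}\big)-\|g\|^p\Big|\le C_12^{-k}.
\]
\end{enumerate}
\end{prop}

The proof occupies the rest of this section.

\subsection{Rescaled coordinates}
Let $\mu$ be the Lebesgue measure on $\Omega:=[0,1]\times(0,\infty)$. For $v\in L_p$, define $\hat v(\omega,t):=t^{-1/p}v(\omega)$. The map $v\mapsto\hat v$ is linear and, for every $s>0$,
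\begin{equation}\label{eq:tail}
  \mu(|\hat v|\ge s)=\frac{\|v\|^p}{s^p}
  \qquad\text{and}\qquad
  \int_{\{|\hat v|\ge s\}}\log\frac{|\hat v|}{s}\,d\mu=\frac{\|v\|^p}{p\,s^p}.
\end{equation}
Let $\PP$ be a Poisson process on $\Omega$ with intensity $M\mu$. We recall that $M^{-1}\sum_{z\in\PP}\psi(z)$ has mean $\int\psi\,d\mu$ and variance $M^{-1}\int\psi^2\,d\mu$. Also, the expected number of ordered pairs of distinct points of $\PP$ that lie in $S\times S'$ is $M^2\mu(S)\mu(S')$.

\subsection{An identity for the norm}
Put $\theta_l:=2^{-|l|}/48$, so that
\begin{equation}\label{eq:theta}
  \sum_{l\in\Z}2\theta_l=\frac18.
\end{equation}
For a vector $v$ and a low level $l$, define $A_l(v)\colon\Omega\to\R^2$ by
\[
  A_l(v):=\sgn(\hat v)\,\1_{\{|\hat v|>\theta_l\}}\cdot\big(|\hat v|-\theta_l,\ \theta_l\big).
\]
Given a chain, define functions $U$ and $W$ on $\Omega$ by
\begin{equation}\label{eq:UW}
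  (U,W):=(\hat g_k,0)+\sum_{l=-k}^{k-1}\big(A_l(a_l)+A_l(b_l)\big).
\end{equation}
By~\eqref{eq:theta},
\begin{equation}\label{eq:Uclose}
  |U-\hat g|\le1/8\qquad\text{and}\qquad|W|\le1/8.
\end{equation}
Although $U$ and $W$ ignore the small values of the low terms, they determine $\|g\|$ exactly.

\begin{lem}\label{lem:identity}
We have $\displaystyle\|g\|^p=\int_\Omega(|U|-1)_+^{p-1}\,(1+W\sgn U)\,d\mu$.
\end{lem}
\begin{proof}
Fix $\omega$ and set $\tau:=t^{1/p}$. The function $u(\tau):=\tau\,U(\omega,\tau^p)$ is the sum of $g_k(\omega)$ and of the quantities $\sgn(v(\omega))\,(|v(\omega)|-\tau\theta_l)_+$, where $v$ runs over the low terms and $l$ is the level of $v$. It is therefore continuous and piecewise linear, with $u(0)=g(\omega)$ and $u'=-W$. The function $F(\tau):=(|u(\tau)|-\tau)_+^p$ equals $|g(\omega)|^p$ at zero and vanishes for large $\tau$. For almost every $\tau$,
\[
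  -F'(\tau)=p\tau^{p-1}(|U|-1)_+^{p-1}(1+W\sgn U).
\]
Since $dt=p\tau^{p-1}d\tau$, integrating over $\tau$ and then over $\omega$ proves the lemma.
\end{proof}

We split this integral according to the size of $U$. For $j\ge0$, let
\begin{align*}
  \phi_j(u)&:=(\min\{|u|,2^j\}-1)_+^{p-1},\\
  \psi_j(u,w)&:=\big(\phi_{j+1}(u)-\phi_j(u)\big)(1+w\sgn u).
\end{align*}
The function $\psi_j$ vanishes when $|u|\le2^j$. On $\R\times[-1,1]$ it is nonnegative, and both its maximum and its Lipschitz constant are at most $C2^{j(p-1)}$. By~\eqref{eq:Uclose}, the function $\psi_j(U,W)$ is supported on $\{|\hat g|>2^{j-1}\}$, a set of measure at most $C2^{-jp}$. Hence, for some $C_2=C_2(p)$,
\begin{equation}\label{eq:bands}
  \|g\|^p=\sum_{j\ge0}I_j,\qquad\text{where}\quad I_j:=\int\psi_j(U,W)\,d\mu\in[0,C_22^{-j}].
\end{equation}
We discard the terms with $j>k$, whose sum is at most $C_22^{-k}$, and estimate each of the others separately.

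\subsection{The words}
The word $\sigma_l(v)$ consists of one part for each $j\in\{0,\dotsc,k\}$. Let $\beta:=(p+2)/4$ and note that $1<\beta<p/2$. Fix $j$ and set
\begin{equation}\label{eq:parameters}
  R:=2^j,\qquad\gamma:=2^{-\beta(k-j)},\qquad M:=R^p\gamma^{-2}=2^{pk}\,2^{-(p-2\beta)(k-j)}.
\end{equation}
Sample a Poisson process $\PP$ with intensity $M\mu$ and give each of its points an infinite sequence of independent fair bits. The first $h$ of these bits form the \emph{$h$-name} of the point. The same process and the same names are used for all $v$ and $l$. Let $Q=Q(p)$ be a large integer, to be chosen below.

\subsubsection*{High levels}
Let $\delta_l:=\gamma\,8^{-l}/4$ and let $\rd_l$ denote rounding towards zero to a multiple of $\delta_l$. For every $z\in\PP$ with $|\hat v(z)|\ge\delta_l$, we list the $Ql$-name of $z$ and the number $\rd_l(\hat v(z))$.

Since $M$ and $1/\gamma$ are at most $2^{pk}\le2^{pl}$, we have
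\begin{equation}\label{eq:high}
  M(5^l/\delta_l)^p\le C^l.
\end{equation}
By~\eqref{eq:tail}, the list has expected length at most $Ql\,C^l$. Summing over the $k+1\le 2l$ values of $j$ gives~(i) for high levels.

\subsubsection*{Low levels}
Call $z\in\PP$ \emph{large} for $v$ if $|\hat v(z)|>R\theta_l$, and \emph{small} for $v$ if $\theta_l<|\hat v(z)|\le R\theta_l$. The \emph{record} of such a point is $A_l(v)(z)$, with its first coordinate rounded towards zero to a multiple of $\gamma\theta_l$. It is specified by a sign and an integer. Put
\[
  \kappa_l:=(2\cdot5^l/\theta_l)^p,\qquad\Lambda:=1+M\kappa_l,\qquad h_l:=\Big\lceil\log_2\frac{\Lambda}{\gamma\theta_l}\Big\rceil.
\]
In expectation, there are at most $\gamma^{-2}\kappa_l$ large points and at most $\Lambda$ small ones. As $|l|\le k$, we may take $Q$ so large that $h_l\le Qk$. We store two objects:
\begin{itemize}
\item a \emph{list} of the $Qk$-names and the records of the large points;
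\item a \emph{table} indexed by $\{0,1\}^{h_l}$. If a string is the $h_l$-name of some small point, then its cell holds the record of one such point. All other cells are empty.
\end{itemize}

By~\eqref{eq:tail}, the entries of the list take at most $Ck\gamma^{-2}\kappa_l$ bits in expectation, and the records in the table take at most $C\Lambda\log(1/(\gamma\theta_l))$. If $q\ge1$ cells are occupied, we specify them by their successive gaps, in at most $Cq\log(2+2^{h_l}/q)$ bits. This bound is concave and increasing in $q$, so its expectation is also at most $C\Lambda\log(1/(\gamma\theta_l))$.

Now $\log(1/(\gamma\theta_l))\le C(1+|l|)(1+k-j)$. Moreover, as $2\beta<p$, the definitions~\eqref{eq:parameters} give
\[
  \sum_{j=0}^kk\gamma^{-2}\le C2^{pk}\qquad\text{and}\qquad\sum_{j=0}^k(1+k-j)M\le C2^{pk}.
\]
It follows that
\[
  \E|\sigma_l(v)|\le C(1+|l|)\kappa_l\,2^{pk}+Ck^3.
\]
For $l\ge0$, we have $\kappa_l\le C10^{pl}$. For $-k\le l<0$, we have $\kappa_l\le C(2/5)^{p|l|}$ and $k^3\le C2^l2^{pk}$. This proves~(i) for low levels.

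\subsection{Decoding}
Fix a chain and keep $j$ fixed. We first recover the sum of the high terms, working downwards and discarding small values at each level. This is what allows the names to become shorter as we descend.

Define functions $v_l$ on $\PP$, for $l\ge k$, by letting $v_l:=0$ for all large $l$ and
\[
  v_l:=\rd_l(v_{l+1})+\rd_l(\hat a_l)+\rd_l(\hat b_l).
\]
Since $4\delta_{l+1}=\delta_l/2$, downward induction gives $|v_l-\hat g_l|\le4\delta_l$. In particular,
\begin{equation}\label{eq:vk}
  |v_k-\hat g_k|\le\gamma/8.
\end{equation}
At each point of $\supp v_l$, one of $|\hat a_l|$, $|\hat b_l|$, and $|\hat g_{l+1}|$ is at least $\delta_l/2$. Let
\[
  H:=\{z\in\PP:|\hat g(z)|>R/2\},\qquad\text{so that}\qquad\E|H|\le2^pMR^{-p},
\]
and let $T$ be the union of $H$, of $\supp v_k$, and of the sets of large points of all low terms. By~\eqref{eq:chain}, \eqref{eq:tail}, and~\eqref{eq:high}, there is a constant $C_3$, independent of $Q$, such that $\E|T|\le C_3^k$ and $\E|\supp v_l|\le C_3^l$.

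Let $\G$ be the event that the points of $T$ have distinct $Qk$-names and that, for every $l>k$, the points of $\supp v_l$ have distinct $Ql$-names. The probability that two of $q$ given points share an $h$-name is at most $\min\{1,q^22^{-h}\}\le q2^{-h/2}$. Choosing $Q$ with $C_32^{-Q/2}\le2^{-p}$, we obtain
\begin{equation}\label{eq:good}
  \P(\G^c)\le\sum_{l\ge k}2^{-pl}\le2\gamma.
\end{equation}

The decoder computes functions $\tilde v_l$ on $\{0,1\}^{Ql}$, starting from zero above the last nonzero term. To obtain $\tilde v_l$, it applies $\rd_l$ to $\tilde v_{l+1}$, shortens the names to $Ql$ bits, appends the two lists of level $l$, and adds up the entries that have equal names. On $\G$, downward induction shows that $\tilde v_l(\alpha)$ is the sum of $v_l(z)$ over the points $z$ with $Ql$-name $\alpha$. Indeed, the only nonlinear operation is $\rd_l$, and it is applied to sums with at most one nonzero summand.

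Next, each low term gives an \emph{answer} to each $\alpha\in\{0,1\}^{Qk}$. If $\alpha$ occurs in its list, the answer is the first record listed with that name. Otherwise it is the content of the cell indexed by the first $h_l$ bits of $\alpha$, an empty cell being read as $(0,0)$. In analogy with~\eqref{eq:UW}, let $(\tilde U(\alpha),\tilde W(\alpha))$ be the sum of $(\tilde v_k(\alpha),0)$ and of all these answers. Note that $|\tilde W|\le1/8$. The decoder computes the first of the two sums
\[
  \tilde Z:=\frac1M\sum_\alpha\psi_j\big(\tilde U(\alpha),\tilde W(\alpha)\big),
  \qquad
  Z:=\frac1M\sum_{z\in H}\psi_j\big(U(z),W(z)\big).
\]

\begin{lem}\label{lem:decode}
We have $\E|Z-I_j|\le C\gamma/R$ and $\E\big[|\tilde Z-Z|\,\1_\G\big]\le C\gamma/R$.
\end{lem}
\begin{proof}
Since $\psi_j(U,W)$ vanishes on $\PP\setminus H$, the variable $Z$ has mean $I_j$ and variance at most $CM^{-1}R^{2p-2}R^{-p}=C\gamma^2/R^2$. This gives the first estimate.

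Assume that $\G$ holds. We claim that only names of points of $H$ contribute to $\tilde Z$. An answer read from a table of level $l$ has first coordinate at most $R\theta_l$ in absolute value. Hence, if $\alpha$ is not the name of a point of $T$, then $|\tilde U(\alpha)|\le R/8$.

Suppose that $\alpha$ is the name of some $z\in T$, and let $v$ be a low term of level $l$. If $z$ is large for $v$, then the answer is the record of $z$. If not, then the first coordinates of both the answer and $A_l(v)(z)$ are at most $R\theta_l$ in absolute value. In either case these coordinates differ by at most $2R\theta_l$. If $z\notin H$, then~\eqref{eq:theta}, \eqref{eq:Uclose}, and~\eqref{eq:vk} yield
\[
  |\tilde U(\alpha)|\le\frac R2+\frac18+\frac R4+\frac\gamma8\le R.
\]
This proves the claim.

Call $z\in H$ \emph{confused} if, for some low term $v$ of level $l$, a point other than $z$ is small for $v$ and has the same $h_l$-name as $z$. The expected number of confused points is at most
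\[
  \E|H|\cdot\sum_{l=-k}^{k-1}2M\kappa_l\,2^{-h_l}\le\E|H|\cdot\sum_{l}2\gamma\theta_l\le\gamma\,\E|H|.
\]
If $z\in H$ is not confused, then each low term answers the name $\alpha$ of $z$ with the record of $z$ when $z$ is large or small for it, and with $(0,0)$ otherwise. Thus $\tilde W(\alpha)=W(z)$ and $|\tilde U(\alpha)-U(z)|\le\gamma/4$. We use the Lipschitz bound on $\psi_j$ at these points and the uniform bound at the confused ones, and obtain
\[
  \E\big[|\tilde Z-Z|\,\1_\G\big]\le\frac{CR^{p-1}\gamma\,\E|H|}{M}\le\frac{C\gamma}{R}.\qedhere
\]
\end{proof}

Let $\tilde I_j$ be the point of $[0,C_2/R]$ nearest to $\tilde Z$. By~\eqref{eq:bands}, \eqref{eq:good}, and Lemma~\ref{lem:decode},
\[
  \E|\tilde I_j-I_j|\le C\gamma/R=C2^{-k}\,2^{-(\beta-1)(k-j)}.
\]
As $\beta>1$, the function $\mathrm{Dec}:=\sum_{j=0}^k\tilde I_j$ satisfies~(ii). This completes the proof of Proposition~\ref{prop:chain}.\qed

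\section{Encoding a metric space}\label{sec:skeleton}

\subsection{The skeleton}
The following construction applies to every finite metric space. We refer to the index $s$ as the \emph{scale}.

\begin{lem}\label{lem:skeleton}
Fix an integer $\Gamma\ge2$. To each metric $\rho$ on $[n]$, $n\ge2$, one can associate a combinatorial structure, its \emph{skeleton}, with the following properties.
\begin{enumerate}
\item[(i)] The skeleton determines sets $\LL_{s,l}$ of pairs of points, called \emph{links}, for $s,l\in\Z$. Each link in $\LL_{s,l}$ has length at most $2\cdot5^{s+l}$.
\item[(ii)] The sum $\sum_s|\LL_{s,l}|$ is at most $n$ if $l<0$ and at most $4n\Gamma^{1-l}$ if $l\ge0$.
\item[(iii)] Whenever $\rho(x,y)\le5^s/2$, the skeleton and the triple $(x,y,s)$ determine sequences $(x_l)_{l\in\Z}$ and $(y_l)_{l\in\Z}$ with $x_l=y_l$ for all large $l$. Each of $\{x_l,x_{l+1}\}$ and $\{y_l,y_{l+1}\}$ is a singleton or a link in $\LL_{s,l}$, and
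\[
  \rho(x_l,y_l)\le5^{s+l}\ \ (l\ge0),\qquad\rho(x,x_l),\,\rho(y,y_l)\le5^{s+l}/4\ \ (l\le0).
\]
\item[(iv)] For $\Phi\ge4$, the metrics with distances in $[1,\Phi]$ have at most $\exp\big(O_\Gamma(n\log n+n\log\log\Phi)\big)$ different skeletons.
\end{enumerate}
\end{lem}
\begin{proof}
Let $N_i:=[n]$ whenever $5^i$ is smaller than all distances. For larger $i$, let $N_i$ be a maximal subset of $N_{i-1}$ whose pairwise distances exceed $5^i$. Define $\pi_i\colon N_{i-1}\to N_i$ to be the identity on $N_i$ and to send every other point to a point within distance $5^i$. Composing these maps, we obtain for each $x$ a point $x^{(i)}\in N_i$ with $\rho(x,x^{(i)})\le5^{i+1}/4$. For $l<0$, let
\[
  \LL_{s,l}:=\big\{\{u,\pi_{s+l}(u)\}:u\in N_{s+l-1}\setminus N_{s+l}\big\}.
\]
Each point leaves the nets at most once, so (i) and (ii) hold for $l<0$.

Let $X_{s,0}$ be the set of points of $N_{s-1}$ that have a \emph{neighbour}, meaning another point of $N_{s-1}$ within distance $5^s$. Distinct points of $N_{s+1}$ cannot be neighbours and cannot share a neighbour. Hence $|X_{s,0}|\le2|N_{s-1}\setminus N_{s+1}|$, and so
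\begin{equation}\label{eq:X0}
  \sum_s|X_{s,0}|\le4n.
\end{equation}

Suppose that $X_{s,l}$ has been defined for some $l\ge0$, and write $r:=5^{s+l}$. Call $u\in X_{s,l}$ \emph{crowded} if at least $\Gamma$ points of $X_{s,l}$ lie within distance $r$ of it. Let $X_{s,l+1}$ be a maximal set of crowded points whose pairwise distances exceed $2r$. The balls of radius $r$ around these points are disjoint, so $|X_{s,l+1}|\le|X_{s,l}|/\Gamma$. Give each crowded point a \emph{parent} in $X_{s,l+1}$ within distance $2r$.

The links of $\LL_{s,l}$ join each crowded point to its parent, if the two are distinct, and each uncrowded point to all other points of $X_{s,l}$ within distance $r$. Thus $|\LL_{s,l}|\le\Gamma|X_{s,l}|$, and (i) and (ii) follow from~\eqref{eq:X0}.

To prove (iii), put $x_l:=x^{(s+l-1)}$ and $y_l:=y^{(s+l-1)}$ for $l\le0$. Then $\rho(x_0,y_0)\le5^s$, so either $x_0=y_0$ or both points lie in $X_{s,0}$. Once the two sequences meet at a level $l\ge0$, we keep them constant. Suppose that $x_l$ and $y_l$ are distinct points of $X_{s,l}$ at distance at most $r=5^{s+l}$. If both are crowded, let $x_{l+1}$ and $y_{l+1}$ be their parents, which are at distance at most $5r$. Otherwise $\{x_l,y_l\}$ is a link, and we put $x_{l+1}:=y_{l+1}:=y_l$. The sequences must meet, because $X_{s,l}$ is eventually empty.

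The skeleton consists of the sets $N_i$ and $X_{s,l}$, the maps $\pi_i$, the crowded points with their parents, and the links. To specify the nets and the maps $\pi_i$, it suffices to give, for each point, the index at which it leaves the nets and its image. Under the assumption in (iv), this index lies between $0$ and $\lceil\log_5\Phi\rceil$. These indices single out at most $2n$ scales at which $X_{s,0}$ may be nonempty. The remaining data are lists of points of total length $O_\Gamma(n)$. This proves (iv).
\end{proof}

\subsection{The encoding theorem}
From now on, skeletons are formed with $\Gamma:=\lceil2C_1\rceil$, where $C_1$ is the constant from Proposition~\ref{prop:chain}.

\begin{thm}\label{thm:encoding}
Let $\eta\in(0,1]$ and let $\rho$ be a metric on $[n]$. There are real functions $Z_{xy}^s$ on words, depending only on $\eta$ and on the skeleton of $\rho$, with the following property. For every $1$-Lipschitz map $f\colon([n],\rho)\to L_p$, there is a random word $\sigma$ such that $\E|\sigma|\le Cn\eta^{-p}$ and
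\begin{equation}\label{eq:encoding}
  \E\Big|Z^s_{xy}(\sigma)-\|f(x)-f(y)\|^p\Big|\le\eta\,5^{sp}\qquad\text{whenever }\rho(x,y)\le5^s/2.
\end{equation}
For all but $Cn\log(2/\eta)$ scales $s$, the functions $Z^s_{xy}$ are constant.
\end{thm}
\begin{proof}
Let $k$ be the least positive integer with $(C_1+p)2^{-k}\le\eta$. For each $s$, each $l\ge-k$, and both orientations $(u,u')$ of each link in $\LL_{s,l}$, form the word $\sigma_l\big(5^{-s}(f(u)-f(u'))\big)$. Let $\sigma$ be the concatenation of these words, in an order determined by the skeleton. By Proposition~\ref{prop:chain}(i) and Lemma~\ref{lem:skeleton}(ii),
\[
  \E|\sigma|\le2^{pk}\Big(\sum_{l<0}2n\,C_12^l+\sum_{l\ge0}8n\,\Gamma^{1-l}C_1^{l+1}\Big)\le Cn\eta^{-p}.
\]

Suppose that $\rho(x,y)\le5^s/2$, take the sequences from Lemma~\ref{lem:skeleton}(iii), and set
\[
  a_l:=5^{-s}\big(f(x_l)-f(x_{l+1})\big),\qquad b_l:=5^{-s}\big(f(y_{l+1})-f(y_l)\big)
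\]
for $l\ge-k$. Then $g_l=5^{-s}(f(x_l)-f(y_l))$, and $\|g\|$ differs from $5^{-s}\|f(x)-f(y)\|\le1/2$ by at most $5^{-k}/2$. Thus~\eqref{eq:chain} holds.

Every term of this chain is either known from the skeleton to be zero or has its word included in $\sigma$. Define $Z^s_{xy}$ to be $5^{sp}$ times the value of $\mathrm{Dec}$ on these words, and to be zero if the procedure cannot be carried out. Then the left-hand side of~\eqref{eq:encoding} is at most $(C_12^{-k}+p5^{-k})5^{sp}\le\eta5^{sp}$.

Finally, at most $Cnk$ scales carry a link of level at least $-k$. At the other scales we may take $Z^s_{xy}=0$, since all terms of the chain vanish.
\end{proof}

\section{Estimating the volume}\label{sec:volume}

\subsection{Lower bound}
For $f\colon[n]\to L_p$, let $D(f)$ be the array $(\|f(i)-f(j)\|^p)_{i<j}$, and let $\C$ be the set of all such arrays. Since the $\ell_p$-sum of two copies of $L_p$ is isometric to $L_p$, the set $\C$ is a convex cone; see~\cite{Ball}. It contains $D(f)$ for every real-valued $f$, and hence also the all-ones array $\1=\frac12\sum_iD(\1_{\{i\}})$.

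\begin{lem}\label{lem:graphs}
There is a $c_0=c_0(p)\in(0,1/2]$ such that the following holds. If $A$ is the adjacency matrix of a graph on $[n]$ with maximum degree at most $\Delta$, where $\Delta\ge1$, then $\1-c_0\Delta^{-1/p}A\in\C$.
\end{lem}
\begin{proof}
Let $y:=\Delta^{-1/p}$ and $b:=1-(1-y)^p+y^p$, and note that $b\ge y$. For each vertex $u$, let $f_u$ be equal to $1$ at $u$, to $y$ at the neighbours of $u$, and to $0$ elsewhere. For $i\ne j$,
\[
  D(f_u)_{ij}=y^p(A_{ui}+A_{uj}-2A_{ui}A_{uj})+\1_{\{u\in\{i,j\}\}}(1-bA_{ij}).
\]
Let $\xi_u$ consist of independent uniform signs on the neighbours of $u$ and of zeros elsewhere. Then
\[
  \E D(\xi_u)_{ij}=A_{ui}+A_{uj}+(2^{p-1}-2)A_{ui}A_{uj}.
\]
As $p>2$, the number $\lambda:=2/(2^{p-1}-2)$ is positive. The array
\[
  \sum_u\Big(D(f_u)+\lambda y^p\,\E D(\xi_u)+(1+\lambda)y^p(\Delta-\deg u)\,D(\1_{\{u\}})\Big)
\]
belongs to $\C$. In this sum, the products $A_{ui}A_{uj}$ cancel, and so do the degrees. What remains is $2(2+\lambda)\1-2bA$. Adding a nonnegative multiple of $\1$ and rescaling, we obtain the lemma with $c_0=1/(2+\lambda)$.
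\end{proof}

Taking $\Delta=n$ and using convexity, we see that $\C$ contains the cube $[1-c_0n^{-1/p},1]^{\binom n2}$. Consequently,
\[
  \M_n^p\supseteq\Big[2-\frac{2c_0}{p}\,n^{-1/p},\ 2\Big]^{\binom n2},
\]
which gives the lower bound in~\eqref{eq:volume}.

\subsection{Upper bound}
The following covering estimate will be used both here and in Section~\ref{sec:sparse}. Note that it does not depend on the number of edges.

\begin{prop}\label{prop:cover}
Consider a graph on $[n]$ with edge set $E$, positive numbers $(\ell_e)$, a probability vector $(\nu_e)$, and $\eps\in(0,1]$. The set
\[
  Y(\ell):=\big\{(d_e^p/\ell_e^p)_{e\in E}:d\text{ is realisable and }d_e\le\ell_e\text{ for all }e\big\}
\]
can be covered by $\exp(Cn\eps^{-p})$ balls of radius $\eps$ in $L_1(\nu)$.
\end{prop}
\begin{proof}
Treating the components separately, we may assume that the graph is connected. Let $\rho$ be the shortest-path metric with edge lengths $\ell_e$. Any $f$ that realises a vector $d\le\ell$ is $1$-Lipschitz with respect to $\rho$. For each edge, let $s(e)$ be the least integer with $\ell_e\le5^{s(e)}/2$, so that $5^{s(e)}\le10\ell_e$. Theorem~\ref{thm:encoding} with $\eta=10^{-p}\eps/3$ gives
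\[
  \E\sum_e\nu_e\,\frac{|Z_e^{s(e)}(\sigma)-d_e^p|}{\ell_e^p}\le\frac\eps3.
\]
By Markov's inequality, there is a word of length at most $Cn\eps^{-p}$ for which this sum is at most $\eps$. The skeleton of $\rho$ does not depend on $f$. We may therefore take as centres the vectors $(Z_e^{s(e)}(\sigma)/\ell_e^p)_e$, where $\sigma$ runs over all words of at most this length.
\end{proof}

Let $B_1^m$ denote the unit ball of $\ell_1^m$, and recall that
\begin{equation}\label{eq:ball}
  \vol(mB_1^m)=(2m)^m/m!\le(2e)^m.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
The upper bound in~\eqref{eq:volume} follows from the last assertion of the theorem, applied to the complete graph with $\ell_e=2$. In proving that assertion we may assume that $m\ge n$. Put $\eps:=(n/m)^{1/p}$.

Up to a null set, $\prod_e[0,\ell_e]$ is the disjoint union of the boxes $\prod_e(\ell_e'/2,\ell_e']$, where each $\ell_e'$ ranges over $\ell_e,\ell_e/2,\ell_e/4,\dotsc$. By Proposition~\ref{prop:cover} with uniform $\nu$, the set $Y(\ell')$ is covered by $C^m$ translates of $\eps mB_1^m$. By~\eqref{eq:ball}, its volume is at most $(C\eps)^m$. The derivative of $t\mapsto t^p$ is bounded below on $[1/2,1]$, so the realisable vectors occupy at most a $(C\eps)^m$ fraction of each box. The same then holds for the union of the boxes.
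\end{proof}

\section{The discrete problem}\label{sec:count}

In this section, we prove Theorem~\ref{thm:count}. Its hypotheses imply that $n>4$.

\subsection{Upper bound}
Let $d$ be a metric that embeds in $L_p$ and has distances in $[1,\Phi]$. Apply Theorem~\ref{thm:encoding} with $\rho=d$ and $\eta=20^{-p}\eps/8$. Take $q$ independent copies of the random word, with $q$ odd, and let $\bar Z^s_{xy}$ be the median of the resulting estimates.

By Markov's and Hoeffding's inequalities, if $d_{xy}\le5^s/2$, then
\begin{equation}\label{eq:median}
  |\bar Z^s_{xy}-d_{xy}^p|\le4\eta\,5^{sp}=\frac\eps2\Big(\frac{5^s}{20}\Big)^p
\end{equation}
with probability at least $1-e^{-q/8}$. For all but $Cn\log(2/\eta)\le Cn^2$ scales the estimate is deterministic, so that~\eqref{eq:median} holds surely. Hence, for some $q\le C\log n$, there is a choice of words of total length at most $Cqn\eps^{-p}$ for which~\eqref{eq:median} holds whenever $d_{xy}\le5^s/2$.

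We record these words and the skeleton of $d$. By Lemma~\ref{lem:skeleton}(iv), this takes at most $Cn(\eps^{-p}\log n+\log\log\Phi)$ bits.

To recover $d_{xy}$, start from the least $s$ with $5^s\ge2\Phi$ and proceed downwards, maintaining the inequality $d_{xy}\le5^s/2$. If $\bar Z^s_{xy}\le(5^s/20)^p$, then~\eqref{eq:median} gives $d_{xy}\le5^{s-1}/2$, and we pass to the scale $s-1$. Otherwise,~\eqref{eq:median} gives $|\bar Z^s_{xy}-d_{xy}^p|\le\frac\eps2\bar Z^s_{xy}$, and we output $(\bar Z^s_{xy})^{1/p}$, which is within a factor $1+\eps$ of $d_{xy}$. The procedure stops because $d_{xy}\ge1$.\qed

\subsection{Lower bound}
Two metrics that differ at some pair by a factor greater than $(1+\eps)^2$ cannot be approximated by the same array. We exhibit two families of metrics that are pairwise separated in this sense.

First, choose a matching with $\lfloor n/2\rfloor$ edges. Give each matched pair a distance in $[1,\Phi/4]$ that is a power of $4$, and let all other distances be $\Phi$. The $p$th power of this metric is a nonnegative combination of the arrays $D(\1_S)$, where $S$ is a matched pair or a singleton, so the metric embeds in $L_p$. There are at least $\lfloor n/2\rfloor!\,\lfloor\log_4\Phi\rfloor^{\lfloor n/2\rfloor}$ choices, and therefore
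\begin{equation}\label{eq:lower1}
  \log\NN_p\ge cn(\log n+\log\log\Phi).
\end{equation}

Second, let $\Delta:=\lfloor(c_0/(3p\eps))^p\rfloor$. If $\Delta=0$, then $\eps\ge c$ and~\eqref{eq:lower1} suffices. Otherwise $c\eps^{-p}\le\Delta\le\eps^{-p}/4\le n/4$. After a common rescaling, Lemma~\ref{lem:graphs} assigns to each graph of maximum degree at most $\Delta$ an $L_p$ metric in which edges have length $1$ and non-edges have length
\[
  (1-c_0\Delta^{-1/p})^{-1/p}\in[1+3\eps,2].
\]
To count such graphs, take two families of $\Delta$ blocks each, all blocks being disjoint and of size $b:=\lfloor n/(2\Delta)\rfloor\ge2$. Join every block of the first family to every block of the second by an arbitrary perfect matching. This gives
\[
  \log\NN_p\ge\Delta^2\log(b!)\ge cn\eps^{-p}\log(2n\eps^p).
\]
Averaging this bound with~\eqref{eq:lower1} completes the proof.\qed

\section{Sparsifying the energy}\label{sec:sparse}

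In this section, we prove Theorem~\ref{thm:sparse}. We use the following two results, in which a convex body is called \emph{symmetric} if it is symmetric about the origin.

\begin{thm}[Bourgain--Milman~\cite{BM}]\label{thm:BM}
There is an absolute constant $a>0$ such that every symmetric convex body $T\subseteq\R^m$ and its polar $T^\circ$ satisfy $\vol(T)\vol(T^\circ)\ge(a/m)^m$.
\end{thm}

\begin{thm}[Reis--Rothvoss~\cite{RR2}]\label{thm:RR}
For every $\alpha>0$ there is an $L>0$ such that the following holds. If a symmetric convex body $P\subseteq\R^m$ has standard Gaussian measure at least $e^{-\alpha m}$, then some point of $LP\cap[-1,1]^m$ has at least $m/2$ coordinates in $\{-1,1\}$.
\end{thm}

\subsection{Upper bound}

\begin{lem}\label{lem:step}
Suppose that $w$ is supported on exactly $m\ge n$ edges. Then there are nonnegative weights $w'$, supported on at most $3m/4$ of these edges, such that $|\En_{w'}(f)-\En_w(f)|\le C(n/m)^{1/p}\,\En_w(f)$ for all $f$.
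\end{lem}
\begin{proof}
Let $\delta:=(n/m)^{1/p}$, let $B:=2\delta mB_1^m$, and consider
\[
  K:=\Big\{(w_ed_e^p)_e:d\text{ is realisable and }\sum_ew_ed_e^p\le m\Big\}\subseteq\R^m.
\]
This set is convex, because $\C$ is, and it contains the origin.

For a point of $K$, the positive integers $k_e:=\lfloor w_ed_e^p\rfloor+1$ have sum at most $2m$, so there are at most $4^m$ possibilities for $(k_e)$. For each of them, apply Proposition~\ref{prop:cover} with radius $\delta$, with $\ell_e=(k_e/w_e)^{1/p}$, and with $\nu_e$ proportional to $k_e$. It follows that $K$ is covered by $C^m$ translates of $B$.

Let $T$ be the closure of $K-K+B$. This symmetric convex body is covered by $C^{m}$ translates of $3B$, so $\vol(T)\le(C\delta)^m$ by~\eqref{eq:ball}. By Theorem~\ref{thm:BM}, the body $P:=2\delta m\,T^\circ$ has volume at least $c^m$. As $T\supseteq B$, we have $P\subseteq[-1,1]^m$, and so the Gaussian measure of $P$ is at least $(2\pi e)^{-m/2}c^m$. As $T\supseteq K\cup(-K)$, homogeneity shows that every $r\in P$ satisfies
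\[
  \Big|\sum_er_ew_ed_e^p\Big|\le2\delta\sum_ew_ed_e^p\qquad\text{for all realisable }d.
\]
Theorem~\ref{thm:RR} supplies an $r\in CP\cap[-1,1]^m$ with at least $m/2$ coordinates in $\{-1,1\}$. Replacing $r$ by $-r$ if necessary, we may assume that at least $m/4$ of them equal $-1$. The weights $w'_e:=(1+r_e)w_e$ are as required.
\end{proof}

Let $m_0:=An\eps^{-p}$, where $A=A(p)$ is large, and apply Lemma~\ref{lem:step} for as long as more than $m_0$ edges remain. Read backwards, the numbers of edges grow at least geometrically. The relative errors therefore sum to at most
\[
  C\Big(\frac n{m_0}\Big)^{1/p}\sum_{i\ge0}\Big(\frac34\Big)^{i/p}\le\frac\eps2.
\]
The final energy lies between $1-\eps/2$ and $e^{\eps/2}$ times the original one, which proves~\eqref{eq:sparse}.\qed

\subsection{Lower bound}
We adapt the test function used in~\cite{BSS} for $p=2$. Let $w$ be the unit weights on the complete graph and suppose that $w'$ satisfies~\eqref{eq:sparse}. Fix a vertex $u$ and let $S$ be its set of neighbours in the support of $w'$. Put $\Delta:=|S|\ge1$ and $r:=n-1-\Delta$, and define
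\[
  f:=\1_{\{u\}}+y\1_S,\qquad\text{where }y:=\Delta^{-1/p}/2.
\]
Then $\En_w(f)=r+\Delta(1-y)^p+\Delta ry^p\le2n$. On the other hand,
\begin{align*}
  \En_{w'}(f)&=(1-y)^p\,\En_{w'}(\1_{\{u\}})+y^p\,\En_{w'}(\1_{S\cup\{u\}})\\
  &\le(1+\eps)\big((1-y)^p(n-1)+y^p(\Delta+1)r\big)\\
  &=(1+\eps)\Big(\En_w(f)-r\big(1-(1-y)^p-y^p\big)\Big).
\end{align*}
Since $1-(1-y)^p-y^p\ge2y(1-y)\ge y$, the lower bound in~\eqref{eq:sparse} forces $ry\le4\eps n$. Thus either $r<n/2$ or $\Delta\ge(16\eps)^{-p}$. Every vertex therefore has degree at least $c\min\{\eps^{-p},n\}$, which finishes the proof of Theorem~\ref{thm:sparse}.\qed

\section{Discussion and open questions}\label{sec:discussion}

\subsection{Further questions}
Our proof of Theorem~\ref{thm:sparse} does not give an efficient algorithm, since we have no efficient membership test for the body $P$ in Lemma~\ref{lem:step}. Can weights $w'$ with support of size $O(n\eps^{-p})$ be found in polynomial time?

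The two bounds in Theorem~\ref{thm:count} may differ by a logarithmic factor when $\eps=n^{-1/p+o(1)}$. By analogy with~\cite{AK}, we expect the lower bound to be the truth. We have also made no attempt to optimise the dependence of the constants on $p$.

Theorem~\ref{thm:volume} leaves open whether $n^{1/p}\,\vol(\M_n^p)^{1/\binom n2}$ converges. It does show that $\M_n^p$, like $\M_n$, contains a cube whose side is comparable to $\vol(\M_n^p)^{1/\binom n2}$. Are the rescaled distances in a uniformly chosen member of $\M_n^p$ asymptotically independent and, if so, what is their law?

\subsection{Other target spaces}
The coordinates of $L_p$ play an essential role in Section~\ref{sec:chains}, and Theorem~\ref{thm:count} is false for the Schatten $p$-class. Given a graph on $[n]$, let $T_i$ be the tensor product of $n$ matrices of size $2\times2$ that has the Pauli matrix $X$ in position $i$, the Pauli matrix $Z$ in each position $j<i$ adjacent to $i$, and the identity elsewhere. Then $T_i$ and $T_j$ anticommute if $ij$ is an edge and commute otherwise, and $T_iT_j$ has trace zero. In the normalised Schatten $p$-norm, their distance is $\sqrt2$ in the first case and $2^{1-1/p}$ in the second. This gives $2^{\binom n2}$ metrics that are distinguishable at a fixed precision. It would be interesting to characterise the Banach spaces that have only $n^{O(n)}$ distinguishable $n$-point subsets at every fixed precision and aspect ratio.

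\end{document}
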